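\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
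\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator*{\hocolim}{hocolim}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{mainThm}{Theorem}
\newtheorem{mainCor}[mainThm]{Corollary}

\title{Fano Hosts for Varieties of Tate Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bondal asked whether the derived category of every smooth projective variety embeds into that of a smooth Fano variety. We give a positive answer for every complex variety with a full exceptional collection, and more generally for every smooth and proper dg category whose diagonal decomposes in $K$-theory. This covers all varieties with an affine paving, Barlow and Dolgachev surfaces, and all finite-dimensional algebras of finite global dimension. The main difficulty is that such categories have moduli, which the host has to follow. We first move these moduli into a degree two cohomology class on a finite polyhedron. We then realize that class by sheaves on a blow-up of a toric variety, and make the blow-up Fano by enlarging its GIT presentation. We also show that products of Fano varieties which are rigid or of bounded dimension cannot serve as hosts in general.
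\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The derived category of a smooth Fano variety always has non-trivial semi-orthogonal decompositions, and their components are often derived categories of varieties of a quite different kind. In 2011, Bondal asked whether every smooth projective variety occurs in this way (see \cite{BBF,KKLL}). A variety $X$ is called a \emph{Fano visitor} if there is a fully faithful exact functor $D(X)\to D(Y)$ with $Y$ a smooth Fano variety, and $Y$ is then called a \emph{Fano host}. The same words make sense when $D(X)$ is replaced by a smooth and proper dg category.

The hosts in the literature come mostly from three constructions.

\subsubsection*{The Cayley trick}
The zero locus of a section of a vector bundle can be traded for a divisor in the associated projective bundle. In this way Bernardara, Bolognesi and Faenzi treated plane curves and some determinantal varieties \cite{BBF}, and Kiem, Kim, Lee and Lee treated all smooth complete intersections in projective space \cite{KKLL}. Further zero loci are considered in \cite{KL}. Hosts for general Enriques surfaces are constructed in \cite{Kuz,Tufo}.

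\subsubsection*{Moduli of vector bundles}
The moduli space of stable bundles of rank two and fixed odd determinant on a curve is a Fano host of the curve \cite{Nar,FK}, and also of its low symmetric powers \cite{TT}.

\subsubsection*{Blow-ups}
A Fano blow-up is a host of its center. For instance, a blow-up of $\PP^2$ in ten general points embeds in $\PP^4$ as a Bordiga surface, and blowing it up gives a Fano fourfold. As noted in \cite[Problem 21]{JS}, this fourfold contains the phantom category of Krah \cite{Krah}.

Each of these constructions starts from a good geometric description of the visitor. None is available for an arbitrary variety with a full exceptional collection, although these varieties are the simplest ones from the categorical point of view. Orlov proved that every proper dg category with a full exceptional collection embeds into the derived category of a tower of projective bundles \cite{Orl}. This is the earlier result closest to ours, but it gives no control on the anticanonical class of the tower.

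\subsection{Results}
Our first result answers Bondal's question for exceptional collections.

\begin{mainThm}\label{thm:A}
Let $\cA$ be a proper pre-triangulated dg category over $\C$ with a full exceptional collection. Then $\cA$ embeds into $D(Y)$ for a smooth rational Fano variety $Y$.
\end{mainThm}

The collection need not be strong, and there is no assumption on its field of definition. We say that a smooth and proper dg category $\cA$ is of \emph{Tate type} if the class of its diagonal bimodule lies in the image of
\[
K_0(\cA^{\op})\otimes K_0(\cA)\longrightarrow K_0(\cA^{\op}\otimes\cA).
\]
Combining Theorem \ref{thm:A} with a theorem of Efimov \cite{Efi}, we obtain the following.

\begin{mainThm}\label{thm:B}
Every smooth and proper dg category of Tate type over $\C$ has a rational Fano host.
\end{mainThm}

\begin{mainCor}\label{cor:C}
The following have rational Fano hosts.
\begin{enumerate}
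\item Smooth projective varieties $X$ such that $\CH^*(X)\to\CH^*(X_F)$ is surjective for every field $F\supset\C$. These include all varieties whose integral Chow motive is a sum of Lefschetz motives, and so all varieties with an affine paving.
\item Smooth projective surfaces with $\CH_0=\Z$ and torsion-free N\'eron--Severi group, such as Barlow and Dolgachev surfaces.
\item Bounded derived categories of finite-dimensional algebras of finite global dimension.
\item The category $D(X)\otimes\cK$, where $X$ is any smooth projective variety and $\cK$ is Krah's phantom.
\end{enumerate}
\end{mainCor}

We do not settle Bondal's question for arbitrary varieties. Our method stops at Tate type, and in particular it says nothing about $D(X)$ when $h^{p,q}(X)\neq0$ for some $p\neq q$.

The main obstacle to Theorem \ref{thm:A} is that an exceptional collection may depend on a transcendental parameter in many places at once. One might hope to supply each parameter by a small Fano variety with moduli, such as a quartic del Pezzo surface, and to do the remaining work with rigid varieties. Our last result shows that this cannot succeed.

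\begin{mainThm}\label{thm:D}
For every $N\geq1$ there is a category $\cA_N$ with a full strong exceptional collection and the following property. If $\cA_N$ embeds into $D(Y_1\times\dots\times Y_s)$ with all $Y_j$ smooth and projective, then some $Y_j$ has dimension at least $N$ and is not defined over $\overline\Q$.
\end{mainThm}

\subsection{Plan of the Paper}
The embedding of Theorem \ref{thm:A} is a composition
\begin{equation}\label{eq:chain}
\cA\hookrightarrow\Perf(\C\sP)\hookrightarrow D(Z\times\FF_1^{\,b})\hookrightarrow D(Y_0\times\FF_1^{\,b}).
\end{equation}

In Section \ref{sec:posets}, we introduce twisted posets. A twisted poset $\sP$ is a finite poset together with a degree two cohomology class on its order complex.

In Section \ref{sec:algebra}, we construct the first functor in \eqref{eq:chain}. After this, all the coefficients of $\cA$ are recorded by the combinatorics of $\sP$ and by finitely many algebraically independent numbers.

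In Section \ref{sec:toric}, we construct the second functor. The variety $Z$ is built from a toric variety and some level sets of characters, and the parameters appear as the levels.

In Section \ref{sec:host}, we construct a Fano host $Y_0$ for every variety of this kind.

In Section \ref{sec:proofs}, we deduce the results stated above.

\subsection*{Notations \& Conventions}
Varieties are defined over $\C$. We write $D(X)$ for the bounded derived category of coherent sheaves with its standard dg enhancement, and $\FF_1$ for the blow-up of $\PP^2$ in a point. For a small dg category $C$, we write $\Mod(C)$ for the derived category of all right modules and $\Perf(C)$ for the perfect ones. We identify objects of $C$ with the modules they represent. An \emph{embedding} is a fully faithful dg quasi-functor.

A dg category over a field is \emph{finite cell} if it has finitely many objects and is obtained by freely adjoining finitely many morphisms one after another, the differential of each being an expression in the earlier ones. It is \emph{directed} if its objects can be numbered $1,\dots,m$ so that there are no morphisms from $i$ to $j$ for $i>j$ and all endomorphisms are scalars. In Sections \ref{sec:posets} and \ref{sec:algebra} the grading is homological, and a complex is \emph{$n$-connective} if its homology vanishes in degrees less than $n$. The order complex of a poset $P$ is denoted by $|P|$.

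\section{Twisted Posets}\label{sec:posets}

Fix $r\geq1$ and numbers $t_1,\dots,t_r\in\C$ which are algebraically independent over $\Q$. Put
\[
\Gamma=\Z^r,\qquad k=\Q(t_1,\dots,t_r)\subset\C.
\]
The map $\gamma\mapsto t^\gamma$ identifies $k$ with the fraction field of the group ring $\Q\Gamma$.

\subsection{Twists and Subdivisions}

\begin{definition}
A \emph{twisted poset} is a category $\sP$ whose objects form a finite poset $P$, such that $\sP(p,q)$ is a $\Gamma$-torsor for $p\leq q$ and is empty otherwise, and such that composition is $\Gamma$-equivariant in each variable. For a field $F\supset k$, we denote by $F\sP$ the $F$-linear category with morphism spaces $F\otimes_{\Z\Gamma}\Z[\sP(p,q)]$.
\end{definition}

Choosing a point in each torsor gives bases $e_{qp}\in F\sP(p,q)$ with
\[
e_{sq}\,e_{qp}=t^{c(p,q,s)}e_{sp},
\]
where $c$ is a simplicial $2$-cocycle on $|P|$. Other choices change $c$ by a coboundary. So, twisted posets on $P$ are classified by $H^2(|P|,\Gamma)$.

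Let $\sd P$ be the poset of non-empty chains in $P$. Pulling the torsors back along $\max\colon\sd P\to P$ defines a twisted poset $\sd\sP$.

\begin{lemma}\label{lem:sd}
Restriction of modules is an embedding $\Perf(\C\sP)\hookrightarrow\Perf(\C\sd\sP)$.
\end{lemma}

\begin{proof}
Both categories are directed and finite-dimensional, so their perfect modules are those with finite-dimensional total homology. Thus restriction preserves perfect modules. It is fully faithful if the multiplication
\[
\C\sP\otimes^L_{\C\sd\sP}\C\sP\longrightarrow\C\sP
\]
is a quasi-isomorphism. Compute the source at a pair $p\leq q$ by the bar complex, using composition to identify each tensor product of lines with $\C\sP(p,q)$. The result is the chain complex of the poset $\{\sigma\mid p\leq\max\sigma\leq q\}$ with constant coefficients $\C\sP(p,q)$. The map $\sigma\mapsto\sigma\cap[p,q]$ is a deformation retraction of this poset onto $\sd[p,q]$, which is contractible.
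\end{proof}

\subsection{Realizing Modules by Diagrams}
A \emph{diagram} in $\sP$ is a finite poset $X$ with a functor $\phi\colon X\to\sP$. It defines an object
\[
N_X=\hocolim_{x\in X}\phi(x)\in\Perf(k\sP).
\]
For $p\in P$, let $X(p)$ be the comma category of pairs $(x,g)$ with $g\in\sP(p,\phi(x))$. It is a poset, and $|X(p)|$ is a free $\Gamma$-complex with finitely many orbits of cells. The bar complex gives
\begin{equation}\label{eq:chains}
\Hom^\bullet(p,N_X)=C_\bullet(|X(p)|,\Q)\otimes_{\Q\Gamma}k.
\end{equation}

\begin{observation}\label{obs:cell}
Let $f\colon S^l\to|X(p)|$ be a continuous map, where $l\geq-1$. Then there is a diagram $X'\supset X$ with the following properties.
\begin{itemize}
\item For $q\not\leq p$, we have $X'(q)=X(q)$.
\item For $q\leq p$, the space $|X'(q)|$ is obtained from $|X(q)|$, up to equivariant homotopy equivalence, by attaching one free orbit of $(l+1)$-cells along the maps induced by $f$.
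\item For $l\geq1$, the object $N_{X'}$ is the cone of the morphism $p[l]\to N_X$ given by the homology class of $f$.
\end{itemize}
\end{observation}

\begin{proof}
By simplicial approximation, we may assume that $f$ comes from a monotone map $W\to X(p)$, $w\mapsto(x_w,g_w)$, where $W$ is the face poset of a triangulation of $S^l$. Put $X'=X\sqcup W\sqcup\{*\}$, with the additional relations $w<*$, and $w<x$ whenever $x_w\leq x$. Extend $\phi$ by the constant functor $p$ on $W\sqcup\{*\}$, and send $w<x$ to $\phi(x_w\leq x)\circ g_w$. Then $X'$ is the Grothendieck construction on $X\leftarrow W\to *$. By \cite{Tho}, the space $|X'(q)|$ is the homotopy pushout of
\[
|X(q)|\longleftarrow|W|\times\sP(q,p)\longrightarrow\sP(q,p),
\]
naturally in $q$. The three statements follow from this and \eqref{eq:chains}.
\end{proof}

\begin{proposition}\label{prop:realize}
For every $N\in\Perf(k\sP)$, there are a diagram $X$ and an integer $n$ with $N_X\simeq N[n]$.
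\end{proposition}

\begin{proof}
We first construct a diagram for which every $|X(p)|$ is contractible. Start with the empty diagram, and treat the elements of $P$ one at a time, larger elements first. When we reach $p$, choose an equivariant cellular map from $|X(p)|$ to $\Gamma\otimes\R$. Its mapping cylinder is contractible, and it is obtained from $|X(p)|$ by attaching finitely many free orbits of cells. We attach these cells using Observation \ref{obs:cell}. This does not affect the elements already treated. For the resulting diagram, \eqref{eq:chains} gives $N_X=0$, since $k$ is flat over $\Q\Gamma$ and $\Q\otimes_{\Q\Gamma}k=0$.

The object $N$ is a bounded complex of finite sums of objects of $P$. After a shift, its terms lie in degrees $m,\dots,2m-2$ for some $m\geq2$. So, there is a sequence $0=N_0,N_1,\dots,N_e=N$ with
\[
N_{j+1}=\Cone(\xi_j\colon p_j[l_j]\to N_j),\qquad m-1\leq l_j\leq2m-3.
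\]
Suppose that $N_X\simeq N_j$ and that every $|X(q)|$ is $(m-1)$-connected. Multiplying $\xi_j$ by a non-zero element of $k$ does not change its cone. By \eqref{eq:chains}, we may therefore assume that $\xi_j$ comes from $H_{l_j}(|X(p_j)|,\Q)$. For an $(m-1)$-connected space, the rational Hurewicz map is surjective in degrees $1,\dots,2m-2$ (see \cite{KK}). So, after a further rescaling, $\xi_j$ is the class of a map $S^{l_j}\to|X(p_j)|$. Observation \ref{obs:cell} now gives $N_{X'}\simeq N_{j+1}$. The new cells have dimension at least $m$, so every $|X'(q)|$ is again $(m-1)$-connected, and we conclude by induction.
\end{proof}

\section{From Exceptional Collections to Twisted Posets}\label{sec:algebra}

The aim of this section is the following statement, which we prove in two steps.

\begin{theorem}\label{thm:poset}
Let $\cA$ be as in Theorem \ref{thm:A}. For a suitable choice of $t_1,\dots,t_r$, there are a twisted poset $\sP$ and an embedding $\cA\hookrightarrow\Perf(\C\sP)$.
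\end{theorem}

\subsection{Step 1: Removing the Algebraic Coefficients}
Shift the objects of the exceptional collection so that all their morphism complexes are $0$-connective. Then $\cA\simeq\Perf(A)$, where $A$ is a directed finite cell category with generators in non-negative degrees. Indeed, one chooses the generators from $i$ to $j$ by induction on $j-i$, and finitely many are enough because $\cA$ is proper.

We can write $A=B\otimes_K\C$, where $B$ is a directed finite cell category over a finitely generated field $K\subset\C$. Enlarging $K$, we may assume that it has transcendence degree $r\geq1$. We take for $t_1,\dots,t_r$ a transcendence basis of $K$, so that $K$ is a finite extension of $k$.

\begin{proposition}\label{prop:cell}
There are a finite cell category $C$ over $k$ and a $k$-linear dg functor $C\to B$ such that the multiplication
\[
B\otimes^L_{C\otimes_kK}B\longrightarrow B
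\]
is a quasi-isomorphism. Consequently, the restriction $\Mod(A)\to\Mod(C\otimes_k\C)$ is fully faithful.
\end{proposition}

The proof follows the pattern of Wall's finiteness argument \cite{Wall}, which was adapted to dg categories in \cite{Efi}. Consider finite cell categories $C$ over $k$ with the same objects as $B$, with generators in non-negative degrees, and with a functor $C\to B$ which is the identity on objects. Put
\[
I(C)=\fib(C\to B),\qquad J(C)=\fib(B\otimes_C^LB\to B).
\]
Let $F_{ij}$ be the free $B\otimes_kB^{\op}$-module on a generator at the pair of objects $(i,j)$. The standard two-term resolution of the diagonal of $C$ gives a semi-free model of $B\otimes^L_CB$. It has a generator of degree $0$ for each object, and a generator of degree $l+1$ for each generator of $C$ of degree $l$. In particular, $J(C)$ has finite-dimensional total homology.

A class $\xi\in H_n(I(C))(i,j)$ is represented by a cycle $z\in C(i,j)$ and an element $w\in B(i,j)$ whose differential is the image of $z$. To \emph{kill} $\xi$ means to pass to $C'=C\langle x\rangle$, where $dx=z$ and $x\mapsto w$.

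\begin{lemma}\label{lem:hurewicz}
Suppose that $I(C)$ is $n$-connective with $n\geq1$. Then $J(C)$ is $(n+1)$-connective, and there is an isomorphism $h\colon H_n(I(C))\to H_{n+1}(J(C))$. If $C'$ is obtained by killing $\xi\in H_n(I(C))(i,j)$, then $J(C')$ is the cone of $h(\xi)\colon F_{ij}[n+1]\to J(C)$.
\end{lemma}

\begin{proof}
Write $I=I(C)$. The map $B\to B\otimes_C^LB$, $w\mapsto w\otimes1$, is a section of the multiplication, and its cone is $B\otimes_C^LI[1]$. Hence $J(C)\simeq B\otimes^L_CI[1]$ as complexes. The first two claims follow from the triangle
\[
I\otimes_C^LI\longrightarrow I\longrightarrow B\otimes_C^LI,
\]
whose first term is $2n$-connective. In the semi-free model, $h(\xi)$ is represented, up to signs, by $1\otimes w-w\otimes1+\partial z$, where $\partial$ is the universal derivation. This cycle is also the differential of the only new generator of $B\otimes^L_{C'}B$.
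\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cell}]
The category $H_0(B)$ is finite-dimensional over $k$, hence finitely presented, and $H_1(B)$ is finite-dimensional. So, we can find $C$ with generators in degrees $0$ and $1$ for which $I(C)$ is $1$-connective. If $I(C)$ is $n$-connective, then $H_n(I(C))$ is finite-dimensional by Lemma \ref{lem:hurewicz}, and killing a basis makes $I(C)$ $(n+1)$-connective. Therefore, for every $n\geq1$, there is $C$ with generators in degrees at most $n$ for which $I(C)$ is $n$-connective. Fix such a $C$, with $n$ at least the largest degree of a generator of $B$ over $K$.

Since $K/k$ is separable, $K$ is a direct factor of the ring $K\otimes_kK$. The corresponding direct summand of $J(C)$ is
\[
J_\Delta(C)=J(C)\otimes_{K\otimes_kK}K=\fib\bigl(B\otimes^L_{C\otimes_kK}B\to B\bigr).
\]
Denote by $F_{ij}^\Delta$ the corresponding summand of $F_{ij}$. It is a free module over $B\otimes_KB^{\op}$, and this category is directed over $K$.

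The module $J_\Delta(C)$ has a finite semi-free model over $B\otimes_KB^{\op}$ with generators in degrees at most $n+1$. It is also $(n+1)$-connective. So, all generators of its minimal model have degree $n+1$, and their differentials vanish for degree reasons. In other words, $J_\Delta(C)$ is a finite direct sum of modules $F^\Delta_{ij}[n+1]$.

View the generators of these summands in $H_{n+1}(J(C))\simeq H_n(I(C))$, and kill them. By Lemma \ref{lem:hurewicz}, the resulting category $C'$ has $J_\Delta(C')=0$. This is the required quasi-isomorphism. It persists after extending scalars from $K$ to $\C$, where it says that restriction is fully faithful.
\end{proof}

\subsection{Step 2: Attaching the Cells}
We work with $k$-linear dg categories up to Morita equivalence. By a \emph{quotient functor} we mean a dg quotient \cite{Dri} followed by idempotent completion. We use three standard properties of such functors.
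\begin{itemize}
\item They are stable under composition, homotopy pushout and extension of scalars.
\item Their essential images are closed under cones, since a Verdier quotient is a full subcategory of its idempotent completion.
\item Restriction of modules along them is fully faithful.
\end{itemize}

For $N\in\cC$, denote by $\cC\langle N\to v\rangle$ the category obtained by freely adjoining an object $v$ and a closed morphism $N\to v$. As a category under $\cC$, it does not change if $N$ is shifted.

\begin{lemma}\label{lem:extension}
For every $N\in\Perf(k\sP)$, there are a twisted poset $\sP'\supset\sP$ and a quotient functor
\[
\Perf(k\sP')\longrightarrow\Perf(k\sP)\langle N\to v\rangle
\]
which extends the natural functor from $\Perf(k\sP)$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:realize}, we may assume that $N=N_X$ for a diagram $\phi\colon X\to\sP$. Define $\sP'$ on the set $P\sqcup X\sqcup\{v\}$ as follows. It contains $\sP$ as a full subcategory, and its other non-empty sets of morphisms are
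\[
\sP'(x,x')=\Gamma\quad(x\leq x'),\qquad\sP'(x,v)=\sP'(v,v)=\Gamma,\qquad\sP'(x,p)=\sP(\phi(x),p).
\]
Composition is given by addition in $\Gamma$ and by $\phi$.

Thus $k\sP'$ is the Grothendieck construction on the functors $k\sP\leftarrow kX\to k$. Giving a functor from $k\sP'$ to a pre-triangulated dg category amounts to giving functors $F$ on $k\sP$ and $G$ on $kX$, an object $v$, and natural transformations
\[
F\circ\phi\longleftarrow G\longrightarrow v,
\]
all in the homotopy coherent sense. Take the quotient by the cones of the morphisms $x\to\phi(x)$ which correspond to the identities of the objects $\phi(x)$. Functors from the quotient are those for which the left arrow is invertible. They amount to $F$, $v$ and a morphism $F(N_X)=\hocolim F\circ\phi\to v$. This is the required universal property.
\end{proof}

\begin{proposition}\label{prop:quotient}
For every finite cell category $C$ over $k$, there are a twisted poset $\sP$ and a quotient functor $\Perf(k\sP)\to\Perf(C)$ whose essential image contains the objects of $C$.
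\end{proposition}

\begin{proof}
We use induction on the number of generators. If there are none, a discrete poset will do. Suppose that the statement holds for $C$, and let $C'$ be obtained by adjoining a null-homotopy of a closed morphism $z\colon i[l]\to j$. Put $N=\Cone(z)$. Null-homotopies of $z$ are the same as retractions of $j\to N$. So, $\Perf(C')$ is obtained from $\Perf(C)\langle N\to v\rangle$ by inverting the composition $j\to N\to v$.

The object $N$ is the image of some $\widetilde N\in\Perf(k\sP)$. We get quotient functors
\[
\Perf(k\sP')\to\Perf(k\sP)\langle\widetilde N\to v\rangle\to\Perf(C)\langle N\to v\rangle\to\Perf(C').
\]
The first comes from Lemma \ref{lem:extension}, and the second is a pushout of the given one. Their composition extends the functor from $\Perf(k\sP)$, so its image contains the objects of $C'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poset}]
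Propositions \ref{prop:cell} and \ref{prop:quotient} give a functor $L\colon\Perf(\C\sP)\to\cA$ such that restriction along $L$ is fully faithful. The restriction of $E\in\cA$ is the module $p\mapsto\Hom^\bullet(L(p),E)$. It has finite-dimensional total homology, so it is perfect.
\end{proof}

\section{A Toric Model for the Twist}\label{sec:toric}

We now realize twisted posets by coherent sheaves. The underlying picture is that of \cite{Bon,FLTZ}, where line bundles on a toric variety model sheaves on the dual real torus. We apply it to all the intersections of some translated subtori at once. Their dual tori then serve as charts for a torus bundle on $|P|$.

\subsection{An Elementary Blow-up}
Let $D$ be a smooth divisor in a smooth variety $S$. Put
\[
\beta(S,D)=\Bl_{D\times\{0\}}(S\times\PP^1).
\]
The projection $\pi\colon\beta(S,D)\to S$ is flat, and $\pi^*D=E+E'$, where $E$ is the exceptional divisor. Both $E$ and $E'$ are $\PP^1$-bundles over $D$, and their normal bundles have degree $-1$ on the fibers. Hence
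\begin{equation}\label{eq:beta}
\begin{gathered}
R\pi_*\cO=R\pi_*\cO(E)=R\pi_*\cO(E')=\cO_S,\\
R\pi_*\cO_E=\cO_D,\qquad R\pi_*\cO_E(E)=0.
\end{gathered}
\end{equation}
If $S$ is toric and $D$ is a prime toric divisor, then $\beta(S,D)$, $E$ and $E'$ are toric.

For a simple normal crossing family of divisors $(D_a)_{a\in\cI}$, let $\beta(S,(D_a))$ be the fiber product over $S$ of the varieties $\beta(S,D_a)$. It is the blow-up of $S\times(\PP^1)^{\cI}$ along transversal centers, so it is smooth.

\begin{definition}\label{def:model}
A \emph{toric model} is a variety $Z=\beta(S,(D_a))$, where $S$ is a smooth projective toric variety and $D_a=\chi_a^{-1}(\lambda_a)$. Here the $\chi_a$ are non-trivial characters which extend to morphisms $S\to\PP^1$, and the $\lambda_a\in\C^*$ are algebraically independent over $\Q$.
\end{definition}

The pencils $\chi_a$ are defined over $\Q$, so the $D_a$ have simple normal crossings by Bertini's theorem.

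\begin{theorem}\label{thm:toric}
For every twisted poset $\sP$, there are a toric model $Z$, an integer $b$ and an embedding $\Perf(\C\sP)\hookrightarrow D(Z\times\FF_1^{\,b})$.
\end{theorem}

The proof takes the rest of this section.

\subsection{Step 1: The Toric Variety}
Write $\Gamma_\R=\Gamma\otimes\R$. Let $\mathcal E\to|P|$ be the principal $\Gamma_\R/\Gamma$-bundle whose Chern class is the class of $\sP$ in $H^2(|P|,\Gamma)$. Choose finitely many compact sets $(U_i)_{i\in V}$, with $|V|\geq2$, whose interiors cover $|P|$ and over which $\mathcal E$ has sections $s_i$.

Put $\cI=V\times\{1,\dots,r\}$ and
\[
T=\Bigl\{y\in(\C^*)^{\cI}\Bigm|\prod_{i\in V}y_{i,\alpha}=t_\alpha\text{ for }\alpha=1,\dots,r\Bigr\}.
\]
For a non-empty subset $J\subset V$, put
\[
\cI(J)=(V\setminus J)\times\{1,\dots,r\},\qquad T_J=\{y\in T\mid y_a=1\text{ for }a\in\cI(J)\}.
\]
Then $T_J$ is a torsor under the torus with character lattice $M_J=\Gamma^J/\Gamma$, where $\Gamma$ is embedded diagonally, $\gamma\mapsto\gamma\mathbf 1$. Every $m\in\Gamma^J$ defines a monomial function $y^m$ on $T_J$, and
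\begin{equation}\label{eq:twist}
y^{m+\gamma\mathbf 1}=t^\gamma y^m.
\end{equation}
This identity is the source of the twist.

Choose $y^0\in T$ with algebraically independent coordinates, which is possible because the $t_\alpha$ are algebraically independent. Taking $y^0$ as the origin makes $T$ a torus, with characters $\chi_a=y_a/y^0_a$. Let $S\supset T$ be a smooth projective toric variety whose fan refines the arrangement of the hyperplanes $\chi_a^\perp$. Each $\chi_a$ extends to a morphism $S\to\PP^1$. We put
\[
D_a=\{y_a=1\}=\chi_a^{-1}(1/y_a^0),\qquad S_J=\bigcap_{a\in\cI(J)}D_a.
\]
The characters $\chi_a$ with $a\in\cI(J)$ form a basis of the kernel of $M_V\to M_J$. So, $S_J$ is a smooth projective toric compactification of $T_J$. Its fan consists of the cones on which these characters vanish. Let $B_\rho$ be the prime toric divisors of $S$, with primitive ray generators $v_\rho$. If $v_\rho$ is a ray of the fan of $S_J$, then $B_\rho$ restricts to the corresponding toric divisor. Otherwise, $B_\rho$ does not meet $S_J$.

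Fix an ample divisor $H=\sum h_\rho B_\rho$ with all $h_\rho>0$. The polytope $\Delta_J\subset M_J\otimes\R$ of $H|_{S_J}$ contains the origin in its interior. Put $d=1+\dim|P|$. Choose a rational number $\epsilon>0$, and then $\delta>0$, such that the following hold for every $J$.
\begin{enumerate}
\item[(a)] A translate of $d\epsilon\Delta_J$ contains at most one point of $M_J$.
\item[(b)] Vectors in $\Gamma_\R^J$ of sup-norm at most $\delta$ project into $\epsilon\Delta_J$.
\end{enumerate}

\subsection{Step 2: The Subdivision}
Let $Q=\sd^nP$, viewed as the poset of closed simplices of a triangulation of $|P|$. Take $n\geq1$ so large that every simplex lies in some $U_i$, and that continuous lifts of $s_i-s_j$ to $\Gamma_\R$ vary by less than $\delta/4$ on every simplex contained in $U_i\cap U_j$. For $\sigma\in Q$, put
\[
J_\sigma=\{i\in V\mid\sigma\subset U_i\}.
\]
If $\sigma\leq\tau$, then $J_\sigma\supset J_\tau$. For each $\sigma$, choose $j\in J_\sigma$ and put $s_\sigma=s_j|_\sigma$.

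For $\sigma\leq\tau$, let $\sQ(\sigma,\tau)$ be the set of continuous lifts $g\colon\sigma\to\Gamma_\R$ of $s_\tau-s_\sigma$. With addition as composition, this is a twisted poset $\sQ$. Its cocycle is the obstruction cocycle to the existence of a section of $\mathcal E$, and we fix the sign of the Chern class accordingly. The iterated maximum map $|Q|\to|P|$ is homotopic to the natural homeomorphism. Therefore
\begin{equation}\label{eq:Q}
\sQ\simeq\sd^n\sP.
\end{equation}

For $i\in J_\sigma$, choose a continuous lift $\widetilde\theta_{\sigma,i}\colon\sigma\to\Gamma_\R$ of $s_i-s_\sigma$, and a rational point $\theta_{\sigma,i}$ within $\delta/2$ of all its values. For $i\notin J_\sigma$, put $\theta_{\sigma,i}=0$. This defines $\theta_\sigma\in\Gamma^V\otimes\Q$, and we attach to $\sigma$ the $\Q$-divisor
\[
A_\sigma=\epsilon\dim(\sigma)H-\sum_\rho\langle\theta_\sigma,v_\rho\rangle B_\rho.
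\]

For $g\in\sQ(\sigma,\tau)$ and $i\in J_\tau$, the function
\[
m_i(g)=\widetilde\theta_{\tau,i}-\widetilde\theta_{\sigma,i}+g
\]
on $\sigma$ is a continuous lift of zero, so it is a constant in $\Gamma$. We get $m(g)\in\Gamma^{J_\tau}$. By construction, for $\gamma\in\Gamma$ and $g'\in\sQ(\tau,\upsilon)$ we have
\begin{equation}\label{eq:additive}
m(g+\gamma)=m(g)+\gamma\mathbf 1,\qquad m(g'\circ g)=m(g')+m(g)|_{J_\upsilon}.
\end{equation}

\begin{lemma}\label{lem:sections}
Let $\sigma\leq\tau$ and $g\in\sQ(\sigma,\tau)$. The restriction of $\cO(\lfloor A_\tau-A_\sigma\rfloor)$ to $S_{J_\tau}$ has no higher cohomology, and its space of sections is the line spanned by $y^{m(g)}$.
\end{lemma}

\begin{proof}
For $\sigma=\tau$, the line bundle is trivial and $y^{m(g)}$ is a non-zero constant. Suppose that $e=\dim\tau-\dim\sigma$ is positive, and write $J=J_\tau$. Rounding down commutes with restriction to $S_J$. The restriction of $A_\tau-A_\sigma$ is an ample $\Q$-divisor with polytope
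\[
\theta_\tau-\theta_\sigma+e\epsilon\Delta_J\subset M_J\otimes\R.
\]
On a complete toric variety, the round-down of a nef toric $\Q$-divisor has no higher cohomology \cite[Theorem 9.3.5]{CLS}. Its sections are spanned by the monomials in its polytope. By (a), this polytope contains at most one lattice point. For any $x\in\sigma$, the vector
\[
m(g)-(\theta_\tau-\theta_\sigma)|_J-g(x)\mathbf 1
\]
has sup-norm at most $\delta$. So, by (b), the polytope contains the class of $m(g)$.
\end{proof}

\subsection{Step 3: Clearing the Denominators}
Let $\nu$ be a common denominator for the coefficients of all the $A_\sigma$. These divisors define line bundles on the $\nu$-th root stack of $S$ along its boundary. Since we need a variety, we break each boundary divisor into $\nu$ pieces instead.

For each $\rho$, apply $\beta$ to $B_\rho$, then apply it to one of the two resulting components, and so on, $\nu-1$ times in all. Doing this for every $\rho$ in turn gives a smooth projective toric variety $\widehat S$ and a flat toric morphism $\pi\colon\widehat S\to S$, with
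\[
\pi^*B_\rho=B_{\rho,0}+\dots+B_{\rho,\nu-1}.
\]
For $A=\sum a_\rho B_\rho$ with all $a_\rho\in\frac1\nu\Z$, put
\[
\cL(A)=\cO\Bigl(\sum_{\rho}\sum_{l=0}^{\nu-1}\lfloor a_\rho+l/\nu\rfloor B_{\rho,l}\Bigr).
\]

\begin{lemma}\label{lem:floor}
For two such divisors $A$ and $A'$, we have
\[
R\pi_*\bigl(\cL(A)^{-1}\otimes\cL(A')\bigr)=\cO(\lfloor A'-A\rfloor),
\]
where the identification is by pullback of rational functions.
\end{lemma}

\begin{proof}
Put $n_\rho=\lfloor a'_\rho-a_\rho\rfloor$. Each coefficient $\lfloor a'_\rho+l/\nu\rfloor-\lfloor a_\rho+l/\nu\rfloor$ equals $n_\rho$ or $n_\rho+1$, and it equals $n_\rho$ when $a_\rho+l/\nu$ is an integer. For a single operation $\beta$, the projection formula and \eqref{eq:beta} show that $\cO(eE+e'E')$ has derived pushforward $\cO(\min(e,e')D)$ whenever $|e-e'|\leq1$. Pushing forward one step at a time, we are left with the minimum of the coefficients over each $\rho$, which is $n_\rho$.
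\end{proof}

\subsection{Step 4: The Exceptional Collection}
Consider the toric model
\[
\varpi\colon Z=\beta\bigl(\widehat S,(\pi^{-1}D_a)_{a\in\cI}\bigr)\longrightarrow\widehat S,
\]
with exceptional divisors $E_a$. For $\sigma\in Q$, put
\[
E_\sigma=\bigcap_{a\in\cI(J_\sigma)}E_a,\qquad\cF_\sigma=\varpi^*\cL(A_\sigma)\otimes\cO_{E_\sigma}.
\]

\begin{lemma}\label{lem:ext}
For $\sigma\leq\tau$, there are isomorphisms $\Ext^\bullet(\cF_\sigma,\cF_\tau)\simeq\C\sQ(\sigma,\tau)$ which are compatible with composition. In particular, these groups are concentrated in degree zero.
\end{lemma}

\begin{proof}
We have $\cI(J_\sigma)\subset\cI(J_\tau)$. By the Koszul resolution, $R\mathcal Hom(\cO_{E_\sigma},\cO_{E_\tau})$ is represented by a complex with terms
\[
\cO_{E_\tau}\Bigl(\sum_{a\in\cI'}E_a\Bigr),\qquad\cI'\subset\cI(J_\sigma).
\]
We push these forward by $\varpi$, using \eqref{eq:beta} and the K\"unneth formula over $\widehat S$. The terms with $\cI'\neq\emptyset$ give zero, and the remaining term gives $\pi^*\cO_{S_{J_\tau}}$. Lemma \ref{lem:floor} and the projection formula then yield
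\[
\Ext^\bullet(\cF_\sigma,\cF_\tau)=H^\bullet\bigl(S_{J_\tau},\cO(\lfloor A_\tau-A_\sigma\rfloor)\bigr).
\]
By Lemma \ref{lem:sections}, this is the line spanned by $y^{m(g)}$. Under these identifications, morphisms are composed by restricting and multiplying functions on the tori $T_J$. So, by \eqref{eq:twist} and \eqref{eq:additive}, the assignment $g\mapsto y^{m(g)}$ is $\Gamma$-equivariant and preserves composition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toric}]
It remains to remove the morphisms from $\cF_\sigma$ to $\cF_\tau$ for $\sigma\not\leq\tau$. If $R\subset\FF_1$ is the $(-1)$-curve, then
\[
H^\bullet(\cO)=H^\bullet(\cO(R))=\C,\qquad H^\bullet(\cO(-R))=0.
\]
Take one copy of $\FF_1$ for each of the $b$ vertices of our triangulation, and let $R_v\subset\FF_1^{\,b}$ be the preimage of $R$ from the copy indexed by $v$. Put $\cG_\sigma=\cO(\sum_{v\in\sigma}R_v)$. Then $\Ext^\bullet(\cG_\sigma,\cG_\tau)$ is spanned by the natural inclusion if $\sigma\leq\tau$, and it vanishes otherwise.

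By Lemma \ref{lem:ext}, the sheaves $\cF_\sigma\boxtimes\cG_\sigma$ form a strong exceptional collection on $Z\times\FF_1^{\,b}$, whose category of morphisms is $\C\sQ$. They generate a copy of $\Perf(\C\sQ)$. This contains $\Perf(\C\sP)$, by \eqref{eq:Q} and Lemma \ref{lem:sd}.
\end{proof}

\section{Construction of the Fano Host}\label{sec:host}

A toric model is usually far from being Fano. In this section, we prove the following.

\begin{theorem}\label{thm:host}
Every toric model $Z=\beta(S,(D_a))$ has a rational Fano host.
\end{theorem}

We correct the anticanonical class by adding coordinates to the GIT presentation of $S$. Repeating Cox coordinates is the familiar wedge construction of toric geometry (see \cite{BBCG}). We give the new coordinates a negative weight under an additional $\C^*$. This makes $Z$ the base of a locus like the center of a standard flip \cite{BO}.

\subsection{The Enlarged Quotient}
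Write $S=U/G$, where $U\subset\C^\ell$ has Cox coordinates $x_1,\dots,x_\ell$ of degrees $B_1,\dots,B_\ell\in\Pic(S)$. Call a set of indices \emph{admissible} if it is the set of non-zero coordinates of a point of $U$. For any ample class $L$, a set is admissible if and only if some monomial in its coordinates has degree a positive multiple of $L$. The degrees of the coordinates in an admissible set generate $\Pic(S)$.

Let $L_a$ be the class of $D_a$. Choose positive integers $n_1,\dots,n_\ell$ such that
\begin{equation}\label{eq:ample}
\Lambda=\sum_j(1+n_j)B_j-\sum_aL_a\quad\text{is ample,}
\end{equation}
and put $n=\sum n_j$. Let $G\times\C^*$ act on the affine space with the following coordinates and weights.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
\text{coordinate}&x_j&x_{j,1},\dots,x_{j,n_j}&u_0,\dots,u_n\\\hline
\text{weight}&(B_j,0)&(B_j,-1)&(0,1)
\end{array}
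\]
Let $U'$ be the open set where $u\neq0$ and the set $\{j\mid(x_j,x_{j,1},\dots,x_{j,n_j})\neq0\}$ is admissible.

\begin{lemma}\label{lem:git}
The quotient $S'=U'/(G\times\C^*)$ is a smooth projective toric variety. The class $(L,1)$ is ample on $S'$ whenever $L$ is ample on $S$, and
\[
-K_{S'}=(\Lambda,1)+\sum_a(L_a,0).
\]
\end{lemma}

\begin{proof}
Let $L$ be ample. A monomial of degree $e(L,1)$ with $e>0$ involves some $u_i$, and the indices $j$ which occur in it form an admissible set. Conversely, at a point of $U'$ there is a non-vanishing monomial in the $x$-coordinates of degree $(eL,-e')$, with $e>0$ and $e'\geq0$. Multiplying it by a power of a non-vanishing $u_i$ gives degree $e(L,1)$. So, $U'$ is the semi-stable locus for $(L,1)$.

The action on $U'$ is free, because the weights of the non-zero coordinates generate $\Pic(S)\oplus\Z$. The only invariant polynomials are the constants. This proves the first two claims. The anticanonical class is the sum of the weights, which is $(\sum(1+n_j)B_j,\,1)$.
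\end{proof}

The locus $W\subset S'$ where all the $x_{j,l}$ vanish is $S\times\PP^n$. Its normal bundle is
\begin{equation}\label{eq:normal}
\cN=\bigoplus_j\cO(B_j)^{\oplus n_j}\boxtimes\cO(-1),
\end{equation}
of rank $n$.

\begin{lemma}\label{lem:extend}
The classes $(L_a,0)$ are globally generated. They have members $D'_a$ which form a simple normal crossing family and satisfy $D'_a\cap W=D_a\times\PP^n$.
\end{lemma}

\begin{proof}
Write $\chi_a=\mu_a/\mu'_a$, where $\mu_a$ and $\mu'_a$ are monomials of degree $L_a$ with no common zero on $U$. A \emph{lift} of a monomial is obtained by replacing each factor $x_j$ either by itself or by some product $x_{j,l}u_i$. The lifts of $\mu_a$ and $\mu'_a$ have degree $(L_a,0)$ and no common zero on $U'$. They span a base point free linear system, which is defined over $\Q$.

Let $D_a'$ be given by $\mu_a-\lambda_a\mu'_a$ plus a linear combination of all the other lifts. Choose the new coefficients, for all $a$ together, to be algebraically independent over the field generated by the $\lambda_a$. Since the $\lambda_a$ are algebraically independent over $\Q$, the tuple $(D'_a)$ is a $\Q$-generic point of the product of these linear systems. Bertini's theorem gives simple normal crossings. The other lifts vanish on $W$, which gives the last claim.
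\end{proof}

\subsection{The Host}
Put $Y_0=\beta(S',(D'_a))$. It is smooth, projective and rational. Theorem \ref{thm:host} follows from the next two lemmas.

\begin{lemma}
The variety $Y_0$ is Fano.
\end{lemma}

\begin{proof}
Let $\eta_a$ be the hyperplane class of the factor $\PP^1$ indexed by $a$, and let $E_a$ be the corresponding exceptional divisor of $Y_0\to S'\times(\PP^1)^{\cI}$. The centers have codimension two, so Lemma \ref{lem:git} gives
\[
-K_{Y_0}=\Bigl((\Lambda,1)+\sum_a\eta_a\Bigr)+\sum_a\bigl((L_a,0)+\eta_a-E_a\bigr).
\]
By \eqref{eq:ample}, the first term is the pullback of an ample class on $S'\times(\PP^1)^{\cI}$. The center indexed by $a$ is the intersection of members of the globally generated classes $(L_a,0)$ and $\eta_a$. So, the second term is globally generated. It is also ample relative to $S'\times(\PP^1)^{\cI}$. Hence the sum is ample.
\end{proof}

\begin{lemma}
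There is an embedding $D(Z)\hookrightarrow D(Y_0)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:extend}, the preimage of $W$ under the flat morphism $Y_0\to S'$ is $Z\times\PP^n$. Its normal bundle is the pullback of $\cN$, which we denote by the same letter. Consider the projection and the inclusion
\[
Z\xleftarrow{\ p\ }Z\times\PP^n\xrightarrow{\ \iota\ }Y_0.
\]
For $F\in D(Z)$, the cone of $L\iota^*\iota_*p^*F\to p^*F$ is an iterated extension of shifts of the objects $p^*F\otimes\wedge^q\cN^\vee$ with $1\leq q\leq n$. By \eqref{eq:normal}, the bundle $\wedge^q\cN$ is a sum of copies of $\cO(-q)$ on each fiber of $p$. Therefore, for $F'\in D(Z)$,
\[
\Ext^\bullet(p^*F\otimes\wedge^q\cN^\vee,p^*F')=\Ext^\bullet(F,F'\otimes Rp_*\wedge^q\cN)=0.
\]
It follows that $\Ext^\bullet(\iota_*p^*F,\iota_*p^*F')=\Ext^\bullet(p^*F,p^*F')=\Ext^\bullet(F,F')$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

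\subsection{Existence of Hosts}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Theorems \ref{thm:poset}, \ref{thm:toric} and \ref{thm:host} provide the three embeddings in \eqref{eq:chain}, the last one after taking the product with $\FF_1^{\,b}$. The variety $Y=Y_0\times\FF_1^{\,b}$ is smooth, rational and Fano.
\end{proof}

For Theorem \ref{thm:B}, we use the following part of Efimov's finiteness theorem.

\begin{theorem}[Efimov \cite{Efi}]\label{thm:efimov}
Let $\cA$ be a homotopically finitely presented dg category over a field. Suppose that the class of its diagonal bimodule lies in the image of $K_0(\cA^{\op})\otimes K_0(\cA)$. Then $\cA$ is Morita equivalent to a dg quotient of a proper pre-triangulated dg category with a full exceptional collection.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Smooth and proper dg categories are homotopically finitely presented \cite{TV}. So, Theorem \ref{thm:efimov} gives a quotient functor $\cC\to\Perf(\cA)$, where $\cC$ has a full exceptional collection. Restriction of modules along it is fully faithful. It preserves perfect modules, because $\cA$ is proper and $\cC$ is smooth. Thus $\Perf(\cA)$ embeds into $\cC$, and Theorem \ref{thm:A} applies to $\cC$.
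\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
In each case, we check that the category is of Tate type.

(1) The assumption, the localization sequence and Noetherian induction show that the map $\CH^*(X)\otimes\CH^*(X')\to\CH^*(X\times X')$ is surjective for every variety $X'$. Filter $K_0(X\times X)$ by dimension of support. Its graded pieces are quotients of the Chow groups, so they are generated by structure sheaves of products of subvarieties. Hence $K_0(X)\otimes K_0(X)\to K_0(X\times X)$ is surjective.

(2) Such a surface has $\CH_0(X_F)=\Z$ for every $F\supset\C$, by \cite{ACP}. It has irregularity zero, so its Picard group does not grow under field extension either. Thus (1) applies. Dolgachev and Barlow surfaces are simply connected, and they have $\CH_0=\Z$ by \cite{BKL} and \cite{Voi}, respectively.

(3) Over $\C$, such an algebra $R$ has a finite bimodule resolution by finite sums of bimodules $Re\otimes e'R$, where $e$ and $e'$ are idempotents.

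(4) By \cite{Krah}, $\cK$ is a non-zero admissible subcategory of $D(\Sigma)$ with $K_0(\cK)=0$, where $\Sigma$ is the blow-up of $\PP^2$ in ten general points. The group $K_0(\cK^{\op}\otimes\cK)$ is a direct summand of $K_0(\cK^{\op}\otimes D(\Sigma))=K_0(\cK^{\op})^{\oplus13}=0$. So, the diagonal of $\cK$ has class zero, and the same holds for the diagonal of $D(X)\otimes\cK$.
\end{proof}

\subsection{Hosts Need Large Non-Rigid Factors}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Take $r=1$ and write $t=t_1$. Let $P$ be the face poset of a triangulation of $\C\PP^N$, and let $\sP$ be its twist by a generator $c\in H^2(\C\PP^N,\Z)$. Put $\cA_N=\Perf(\C\sP)$. On each chain of objects, a normalized Hochschild cochain of $\C\sP$ is a scalar multiple of the composition map. So, exactly as in the untwisted case \cite{GS}, we have an isomorphism of rings
\[
\HH^\bullet(\cA_N)=H^\bullet(|P|,\C)=\C[c]/(c^{N+1}).
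\]

Choose a derivation $\partial$ of the field $\C$ with $\partial t=t$. For a dg category $\cC$ over $\C$, base change along $\mathrm{id}+\varepsilon\partial\colon\C\to\C[\varepsilon]/(\varepsilon^2)$ is a first order deformation. Its class $\kappa(\cC)\in\HH^2(\cC)$ is obtained by applying $\partial$ to the structure constants of $\cC$. This class is compatible with restriction to full subcategories and additive for tensor products. It vanishes if $\cC$ is defined over $\overline\Q$. The structure constants of $\C\sP$ are $t^{c(p,q,s)}$, so $\kappa(\cA_N)=c$.

An embedding of $\cA_N$ into $D(Y_1\times\dots\times Y_s)$ gives ring homomorphisms
\[
\psi_j\colon\HH^\bullet(Y_j)\longrightarrow\HH^\bullet(\cA_N)\qquad\text{with}\qquad\sum_j\psi_j\bigl(\kappa(Y_j)\bigr)=c.
\]
For some $j$, the class $\psi_j(\kappa(Y_j))$ is a non-zero multiple of $c$. Then $\kappa(Y_j)^N\neq0$ in $\HH^{2N}(Y_j)$. So, $Y_j$ is not defined over $\overline\Q$. Moreover $\dim Y_j\geq N$, since $\HH^l(Y_j)=0$ for $l>2\dim Y_j$.
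\end{proof}

\begin{remark}
The hosts constructed here are very large, and the proof gives no useful bound on their dimension. We do not know whether the least dimension of a Fano host of $\cA$ can be bounded in terms of the length of an exceptional collection in $\cA$.
\end{remark}

\end{document}
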